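\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Hp}{H^{\mathrm p}}

\begin{document}
\title{Top dimensional quasiflats in cocompact $CAT(0)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an $n$--dimensional $CAT(0)$ space which is either proper and cocompact, or a piecewise Euclidean complex with finitely many shapes of cells. We prove that each $n$--quasiflat in $X$ lies at finite Hausdorff distance from a finite union of flat simplicial cones. This extends the quasiflat theorems for cube complexes and for $2$--complexes, and in the cocompact case no cell structure is needed. The proof gives an exact description of the support set of the quasiflat: it is a finite union of products of a flat cone with a compact space.
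\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Summary of results}
An \emph{$n$--quasiflat} in a metric space $X$ is the image of a map $\phi\colon\E^n\to X$ such that, for some constants $L\ge1$ and $A\ge 0$,
\[
L^{-1}|a-b|-A\le d(\phi(a),\phi(b))\le L|a-b|+A\qquad(a,b\in\E^n).
\]
When $n$ is as large as $X$ allows, one expects a higher dimensional Morse lemma: the quasiflat should follow finitely many flat pieces at bounded distance. Many proofs of quasi-isometric rigidity begin with such a statement. It is known in the following settings.
\begin{itemize}
\item Symmetric spaces and Euclidean buildings, where the pieces are Weyl cones \cite{KLe,EF}.
\item Cocompact piecewise Euclidean $CAT(0)$ $2$--complexes, where a quasiflat is close to a set that is locally flat outside a compact set \cite{BKS}. See also \cite{Xie}. The authors of \cite{BKS} note that this theorem is not among those of their results which adapt to higher dimensions.
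\item $n$--dimensional $CAT(0)$ cube complexes, where the pieces are orthants, by a theorem of Huang \cite{Hua}. This was later extended to hierarchically hyperbolic spaces \cite{BHS}, to coarse median spaces \cite{Bow}, and to Morse quasiflats in proper cube complexes \cite{HKS}. Recent refinements are in \cite{BBP}.
\end{itemize}
These results rely on Weyl chambers, on dimension two, or on medians. For a general proper $CAT(0)$ space, the best result we know is that a top rank quasiflat, or more generally a Morse quasiflat, is \emph{sublinearly} close to a geodesic cone \cite{KLa,HKS}. It gives neither a bounded distance nor flat pieces.

We show that for top dimensional quasiflats no special structure is required. A \emph{flat cone} of dimension $k\ge0$ is a space isometric to $\{\sum a_iv_i\mid a_i\ge 0\}$, where $v_1,\dots,v_k$ is a basis of $\E^k$. The \emph{dimension} of a $CAT(0)$ space is its geometric dimension, that is, the supremum of the covering dimensions of its compact subsets \cite{Kle}.

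\begin{thm}\label{main}
Let $X$ be a $CAT(0)$ space of dimension $n\ge1$ which satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] $X$ is proper and its isometry group acts cocompactly.
\item[(b)] $X$ is a piecewise Euclidean polyhedral complex with finitely many isometry types of cells.
\end{enumerate}
Then for every $n$--quasiflat $Q\subset X$ there are finitely many $n$--dimensional flat cones $C_1,\dots,C_k\subset X$ such that
\[
d_H(Q,\,C_1\cup\dots\cup C_k)<\infty .
\]
\end{thm}

Here $d_H$ is the Hausdorff distance. Case (a) covers every $n$--dimensional $CAT(0)$ space with a geometric group action, and to our knowledge it is new even for $n=2$. Case (b) requires neither local finiteness nor a group action, and it includes all $n$--dimensional $CAT(0)$ cube complexes. For these, \cite{Hua} shows that the cones can be taken to be orthant subcomplexes. That feature does not generalize: a complex as in (b) may be bi-Lipschitz to $\E^3$ and contain no $3$--dimensional orthant at all. Moreover, neither properness nor cocompactness can be dropped from (a). See Section \ref{examples} for these examples.

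\begin{cor}\label{boundary}
Let $X$ and $Q$ be as in Theorem \ref{main}. The limit set $\Lambda$ of $Q$ is a finite union of spherical $(n-1)$--simplices, isometrically embedded in the Tits boundary. For every $p\in X$, the union of the rays from $p$ to $\Lambda$ is at finite Hausdorff distance from $Q$.
\end{cor}

Theorem \ref{main} is the coarse form of an exact statement. A \emph{block} is a space isometric to a product $C\times K$, where $C$ is a flat cone and $K$ is a compact metric space.

\begin{thm}\label{structure}
Let $X$ and $Q$ be as in Theorem \ref{main}. There is a subset $S\subset X$ which is a finite union of blocks and satisfies $d_H(Q,S)\le D(n,L,A)$. In case (b), $S$ is a subcomplex, and it is a finite union of isometrically embedded convex Euclidean polyhedra.
\end{thm}

The set $S$ is the support set of the homology class of $Q$. We will use only three of its properties. For $x\in S$ write $B_r(x)=S\cap B(x,r)$, where $B(x,r)$ is the open ball.

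\begin{definition}\label{admissible}
A nonempty closed subset $S$ of a complete $CAT(0)$ space $X$, with the restricted metric, is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(E)] (Extension) For $p\in X$ and $x\in S\setminus\{p\}$, the segment $\overline{px}$ extends to a ray whose part beyond $x$ lies in $S$.
\item[(D)] (Doubling) There is a constant $N$ such that no ball $B_{2r}(x)$ contains more than $N$ points with pairwise distances $>r$.
\item[(F)] (Finitely many local patterns) For each $r>0$ there is a compact metric space $Z_r$ such that every pointed ball $(B_r(x),x)$ is isometric to a pointed open $r$--ball of $Z_r$.
\end{enumerate}
\end{definition}

\begin{thm}\label{blocks}
Every admissible set is a finite union of blocks.
\end{thm}

Two natural strengthenings of Theorem \ref{main} are not settled here. First, one would like to replace the dimension of $X$ by its rank, as is possible for cube complexes \cite{Bow,HKS}. We have neither a proof nor a counterexample; when $\dim X>n$ the support set may be empty, and our method does not apply. Second, we do not bound the number of cones in terms of $X$, $L$ and $A$. Uniform statements in the median setting are proved in \cite{Bow}.

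\subsection{Sketch of proofs}
The proof has four steps.

\textit{Step 1:} As in \cite{BKS,Hua}, we replace $Q$ by its support set $S$, which satisfies (E) and (D). We then observe that (F) is automatic in a proper cocompact space: the part of $S$ in a ball is determined by a relative homology class, and only finitely many such classes can occur. Property (F) takes over the role played by isolated suspensions in \cite{BKS}.

\textit{Step 2:} Let $\gamma$ be a ray tending to a boundary point $\xi$ of $S$. If $x\in S$ and $d(x,\gamma(t))/t$ is small, but not too small, then near $x$ the set $S$ almost splits off a line pointing to $\gamma(t)$. This is a cone splitting argument, in the spirit of \cite{CN,LN}. By (F), an almost splitting is close to an exact local splitting.

\textit{Step 3:} The main step shows that, in a conical neighbourhood of $\xi$, nearby rays from points of $S$ to $\xi$ are exactly parallel. We take a point where this fails and where the local Euclidean factor has least dimension. Sliding the point along that factor sweeps out a convex set $M$ of points where it also fails. Step 2 forces $M$ to contain a ray to $\xi$, which is a contradiction.

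\textit{Step 4:} By Step 3, the part of $S$ near $\xi$ is modelled on a product $\R\times S_1$. By induction $S_1$ is a finite union of blocks, and this covers $S$ near $\xi$ by finitely many blocks. Compactness of the boundary of $S$ finishes the proof.

\subsection{Organization of the paper}
Section \ref{prelim} contains background and a linear algebra for local splittings. Step 1 is carried out in Section \ref{support}, Step 2 in Section \ref{splitting}, and the last two steps in Section \ref{structuresec}. Section \ref{examples} gives the examples.

\section{Preliminaries}\label{prelim}
All $CAT(0)$ spaces are complete, subsets carry the restricted metric, and products are $\ell^2$--products. Rays and lines have unit speed unless we say otherwise.

\subsection{$CAT(0)$ spaces}\label{cat}
Besides the convexity of distance functions, and the fact that local geodesics are geodesics, we use the following facts about a $CAT(0)$ space $X$.
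\begin{enumerate}
\item[(i)] The union of the lines parallel to a given line is a closed convex subset, and it splits as $\R\times X_1$ \cite[II.2.14]{BH}.
\item[(ii)] If $C,C'$ are closed and convex, and $d(\cdot,C')|_C$ and $d(\cdot,C)|_{C'}$ are constant, then the convex hull of $C\cup C'$ is isometric to $C\times[0,d(C,C')]$ \cite[II.2.12]{BH}.
\item[(iii)] A map from a complete connected length space to $X$ which is locally an isometric embedding is an isometric embedding \cite[II.4.14]{BH}.
\end{enumerate}
The \emph{Tits cone} $C_TX$ is the set of asymptotic classes of constant speed rays, with the metric $d(a,b)=\lim_{t\to\infty}d(a(t),b(t))/t$. It is a complete $CAT(0)$ space \cite[II.9.20, II.3.14]{BH}, and its unit sphere is the Tits boundary. For $p\in X$, the map $\exp_p\colon C_TX\to X$ evaluates at time $1$ the representative which starts at $p$. It is $1$--Lipschitz.

\subsection{Limits of admissible sets}
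Iterating (D) bounds, in terms of $N$ and $\eta$, the size of an $\eta r$--separated subset of $S$ of diameter at most $r$. In particular an admissible set is proper.

Fix a non-principal ultrafilter $\omega$. Given $x_i\in S$, let $(X_\omega,S_\omega,x_\omega)$ be the ultralimit of $(X,S,x_i)$, without rescaling.

\begin{lem}\label{limit}
If $S$ is admissible, then $S_\omega$ is admissible in $X_\omega$ with the same constant $N$. Every ball of $S_\omega$ is isometric to a ball of $S$.
\end{lem}

\begin{proof}
The space $X_\omega$ is $CAT(0)$ and $S_\omega$ is complete. Property (E) follows by taking limits of rays. Property (D) passes to the limit because it forbids a configuration defined by strict inequalities.

Let $y=\lim_\omega y_i$ with $y_i\in S$. Choose pointed isometries $\varphi_i\colon B_r(y_i)\to B(z_i,r)\subset Z_r$, and put $z=\lim_\omega z_i$. Their limit
\begin{equation}\label{phi}
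\varphi_\omega\colon B_r(y)\to B(z,r)
\end{equation}
is an isometric embedding. It is onto, since each point of $B(z,r)$ lies in $B(z_i,r)$ for $\omega$--almost all $i$. This proves (F). If $r>1$ and $d(z_i,z)<1$, then $B_{r-1}(y)$ is isometric to $B_{r-1}(\varphi_i^{-1}(z))\subset S$.
\end{proof}

\subsection{Linear functions}
Admissible sets need not be convex, or even connected, so we describe local splittings by a distance identity. The idea of organizing splittings into a Euclidean space of functions is borrowed from the study of affine functions in \cite{LS}.

Let $B$ be a nonempty open subset of a complete metric space. A function $h\colon B\to\R$ is \emph{linear} if there is $\lambda\ge0$ such that, for every $y\in B$ and all $s$ close enough to $0$, some point $y^h_s\in B$ satisfies
\begin{equation}\label{lin}
d(y^h_s,z)^2=d(y,z)^2+2s\,(h(y)-h(z))+s^2\lambda^2\qquad\text{for all }z\in B .
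\end{equation}
The model is the first coordinate of a product $\R\times Y$. We write $y+h$ for the point satisfying \eqref{lin} with $s=1$, whenever there is one.

\begin{lem}\label{linear}
The linear functions on $B$, modulo constants, form an inner product space $E(B)$ in which $|h|=\lambda$. For $v,w\in E(B)$ and $y,z\in B$ the following hold.
\begin{enumerate}
\item The point $y+v$ exists if $\bar B(y,|v|)\subset B$.
\item Whenever the left hand sides are defined,
\[
(y+v)+w=y+(v+w),\quad d(y+v,y+w)=|v-w|,\quad d(y+v,z+v)=d(y,z).
\]
\item Restriction to a nonempty open set $B'\subset B$ is a linear isometric embedding $E(B)\to E(B')$.
\end{enumerate}
\end{lem}

\begin{proof}
Equation \eqref{lin} determines $y_s=y^h_s$, because it prescribes all distances from that point. Taking $z=y$ and $z=y_s$ gives $d(y,y_s)=|s|\lambda$ and $h(y_s)=h(y)+s\lambda^2$. Substituting back gives $(y_s)_t=y_{s+t}$ and $d(y_s,y_t)=|s-t|\lambda$. So the set of $s$ for which $y_s$ exists is open. If $\bar B(y,\rho)\subset B$, then by completeness this set meets $\{s\mid |s|\lambda\le\rho\}$ in a closed subset, and hence contains it. This proves (1). If $\lambda=0$ then $y_s=y$, and $h$ is constant.

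Let $g$ be another linear function, with constant $\mu$. Expand $d(y^h_s,z^g_t)^2$ using \eqref{lin} for $h$ and for $g$, in the two possible orders. Comparing the results gives
\[
\frac{g(y^h_s)-g(y)}{s}=\frac{h(z^g_t)-h(z)}{t}.
\]
So both sides equal a number $\langle g,h\rangle$ which is independent of $y,z,s,t$. It is symmetric, it is linear in $g$, and $\langle h,h\rangle=\lambda^2$. Applying \eqref{lin} twice shows that $(y^h_s)^g_s$ satisfies \eqref{lin} for the function $g+h$, with $\lambda^2$ replaced by $\lambda^2+2\langle g,h\rangle+\mu^2$. Thus $g+h$ is linear, and the first identity of (2) holds. Scalar multiples of $h$ are clearly linear. The other identities follow from \eqref{lin} and $g(y+h)=g(y)+\langle g,h\rangle$. Assertion (3) is clear from the definition.
\end{proof}

The space $E(B)$ and the operation $+$ depend only on the metric space $B$. For an admissible set $S$ and $x\in S$, put
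\[
E_r(x)=E(B_r(x)),\qquad k_r(x)=\dim E_r(x).
\]
The function $k_r(x)$ is nonincreasing in $r$. The points $x+v$ with $|v|<r$ form a Euclidean ball, so $k_r(x)\le N$ by (D). Lemma \ref{linear} also gives the following.

\begin{lem}\label{translate}
If $v\in E_{r+2}(x)$ and $|v|\le1$, then $y\mapsto y+v$ is an isometry from $B_r(x)$ onto $B_r(x+v)$, with inverse $y\mapsto y+(-v)$.
\end{lem}

The next lemma is where (F) turns approximate splittings into exact ones.

\begin{lem}\label{transfer}
Let $S$ be admissible, $x_i\in S$, $r>1$, and let $e\in E(S_\omega)$ be a unit vector. For $\omega$--almost all $i$ there are unit vectors $v_i\in E_r(x_i)$ such that $\lim_\omega(x_i+v_i)=x_\omega+e$.
\end{lem}

\begin{proof}
Take $\varphi_i$ and $\varphi_\omega$ as in \eqref{phi}, for the points $x_i$ and the radius $r+1$. The isometry $\varphi_\omega$ carries $e$ to a unit vector $v\in E(B(z,r+1))$. For almost all $i$ we have $B(z_i,r)\subset B(z,r+1)$. Let $v_i$ be the pullback by $\varphi_i$ of the restriction of $v$ to $B(z_i,r)$. Then $\varphi_i(x_i+v_i)=z_i+v$, and this converges to $z+v=\varphi_\omega(x_\omega+e)$.
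\end{proof}

\section{Support sets of proper homology classes}\label{support}
In this section $X$ is a $CAT(0)$ space of dimension $n$, and homology has coefficients in $\mathbb Z/2$. Lemmas \ref{detect}, \ref{extension} and \ref{quasiflat} are essentially contained in \cite{BKS} and the appendix of \cite{Hua}. We include short proofs.

\subsection{Proper homology and geodesic extension}
For every open set $V\subset X$ we have
\begin{equation}\label{vanish}
H_{n+1}(X,V)=0
\end{equation}
by \cite[Theorem A]{Kle}. The coefficients play no role here. Indeed, the image of a relative cycle is a compact set of covering dimension at most $n$. Its inclusion in $X$ is therefore homotopic, by an arbitrarily small homotopy, to a map that factors through an $n$--dimensional nerve.

\begin{lem}\label{detect}
Let $F\subset X$ be closed and let $\alpha\in H_n(X,X\setminus F)$ be nonzero. Then $\alpha$ has nonzero image in $H_n(X,X\setminus\{x\})$ for some $x\in F$.
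\end{lem}

\begin{proof}
Represent $\alpha$ by a chain $z$, with compact image $|z|$. Call a closed set $F'$ \emph{null} if it misses $|\partial z|$ and $z$ is trivial in $H_n(X,X\setminus F')$. Closed subsets of null sets are null, and so are closed sets which miss $|z|$. For null sets $F',F''$, the Mayer--Vietoris sequence and \eqref{vanish} show that
\[
H_n(X,X\setminus(F'\cup F''))\to H_n(X,X\setminus F')\oplus H_n(X,X\setminus F'')
\]
is injective. So $F'\cup F''$ is null.

Suppose every point of $F$ is null. Since chains have compact image, each such point is the center of a null closed ball. Finitely many of the corresponding open balls cover $F\cap|z|$, and the rest of $F$ misses $|z|$. Hence $F$ is null, a contradiction.
\end{proof}

A \emph{proper chain} is a formal sum of singular simplices, only finitely many of which meet any given bounded set. Let $\Hp_n(X)$ be the resulting homology group. A class $[\sigma]\in\Hp_n(X)$ and a bounded closed set $F$ determine a class $[\sigma]_F\in H_n(X,X\setminus F)$, by discarding the simplices which miss $F$. The \emph{support set} of $[\sigma]$ is
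\[
S=S_{[\sigma]}=\{x\in X\mid[\sigma]_{\{x\}}\neq0\}.
\]
It is closed and lies in the image of $\sigma$. So its bounded closed subsets are compact.

\begin{lem}\label{extension}
The support set $S$ satisfies \textup{(E)}.
\end{lem}

\begin{proof}
Let $x\in S$, $p\ne x$ and $\rho>0$. Let $h\colon X\to X$ be the geodesic contraction towards $p$ by the factor $d(p,x)/(d(p,x)+\rho)$. The contractions with larger factors give a homotopy from $h$ to the identity, under which preimages of bounded sets are bounded. Hence $h_*[\sigma]=[\sigma]$. For $F=h^{-1}(x)$ we get $h_*[\sigma]_F=[\sigma]_{\{x\}}\ne0$. By Lemma \ref{detect}, $F$ meets $S$. That is, there is $y\in S$ with $x\in\overline{py}$ and $d(x,y)=\rho$.

Repeating this step extends $\overline{px}$ to a ray which meets $S$ at all distances $\rho,2\rho,\dots$ beyond $x$. Since $S$ is proper, these rays subconverge as $\rho\to0$, and the limit is the required ray.
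\end{proof}

\subsection{Finiteness of local patterns}
\begin{lem}\label{patterna}
If $X$ is proper and cocompact, then $S$ satisfies \textup{(F)}.
\end{lem}

\begin{proof}
Fix $r$ and $o\in X$. Choose $R$ so that every $r$--ball of $X$ can be moved into $F=\bar B(o,R)$ by an isometry. We claim that the classes $[\tau]_F$, for $[\tau]\in\Hp_n(X)$, form a finite set.

After subdividing, we can represent $[\tau]_F$ by a finite chain in $\bar B(o,R+6)$ whose simplices have diameter at most $1$ and whose boundary misses $\bar B(o,R+5)$. Choose a map $\nu$ from $\bar B(o,R+6)$ to a finite set, moving each point by at most $1$. Replace each singular simplex with vertices $x_0,\dots,x_n$ by the straight simplex on $\nu(x_0),\dots,\nu(x_n)$, defined by iterated geodesic coning. This operation commutes with taking faces. The geodesic homotopy from the old simplex to the new one moves points by at most $3$, so the class in $H_n(X,X\setminus F)$ is unchanged. There are finitely many such straight simplices, hence finitely many chains made of them. This proves the claim.

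The compact set $S_{[\tau]}\cap F$ depends only on $[\tau]_F$, so there are finitely many such sets. Let $Z_r$ be their disjoint union, with distinct pieces at distance $2R$. If $x\in S$ and $g$ is an isometry with $gB(x,r)\subset F$, then $g$ maps $B_r(x)$ onto an $r$--ball of $S_{g_*[\sigma]}\cap F$.
\end{proof}

\begin{lem}\label{patternb}
Let $X$ be a piecewise Euclidean complex with finitely many isometry types of cells. Then $S$ is a subcomplex. If $S$ satisfies \textup{(D)}, then it satisfies \textup{(F)}.
\end{lem}

\begin{proof}
Along an open cell, $X$ is locally the product of the cell with a cone. So the vanishing of $[\sigma]_{\{x\}}$ is a locally constant condition on each open cell. Since $S$ is closed, it is a subcomplex.

Fix $r$. For $x\in S$, let $K$ be the union of the closed cells of $S$ which meet $B(x,r)$. The cells of $X$ have bounded diameter and uniformly separated barycenters. So by (D) there are $m$ and $R$, independent of $x$, such that $K$ has at most $m$ cells and diameter at most $R$. There is also $m'$ such that each geodesic of length at most $R$ lies in a subcomplex with at most $m'$ cells (\cite[Chapter I.7]{BH}; see \cite[Lemma 2.3]{Hua}).

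Hence the distance between two points of $K$ is the minimum of their intrinsic distances in the subcomplexes $K'\supset K$ with at most $m+m'$ cells. The metric on $K$ is therefore determined by the complex $K$, together with the set of isomorphism types, relative to $K$, of the extensions $K'$ which occur in $X$. There are finitely many possibilities for these data. So $K$ has finitely many possible isometry types, and we take $Z_r$ to be their disjoint union, with the pieces far apart.
\end{proof}

\subsection{The support set of a quasiflat}
\begin{lem}\label{quasiflat}
For every $n$--quasiflat $Q\subset X$ there is a class in $\Hp_n(X)$ whose support set $S$ satisfies \textup{(D)} and $d_H(Q,S)\le D(n,L,A)$.
\end{lem}

\begin{proof}
All constants below depend only on $n$, $L$ and $A$. Straightening $\phi$ on the simplices of a standard triangulation of $\E^n$ changes it by a bounded amount, so we may assume that $\phi$ is continuous. Let $[\sigma]$ be the image of the fundamental class of $\E^n$. Then $S\subset\phi(\E^n)$.

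On the image of a sufficiently separated net of $\E^n$, the inverse of $\phi$ is Lipschitz. Extend it coordinatewise to a Lipschitz map $\psi\colon X\to\E^n$. Then $|\psi\phi(a)-a|\le D'$ for all $a$ and some constant $D'$. Fix $a\in\E^n$, and let $z$ be the image under $\phi$ of a fundamental chain of $\bar B(a,D'+1)$. Then $\psi_*z$ is nontrivial in $H_n(\E^n,\E^n\setminus\{a\})$. By Lemma \ref{detect}, $z$ is nontrivial in $H_n(X,X\setminus\{x\})$ for some $x\in\psi^{-1}(a)$. Since $\phi^{-1}(x)\subset\bar B(a,D')$, the chain $z$ represents $[\sigma]_{\{x\}}$. Thus $x\in S\cap\phi(\bar B(a,D'))$, and this bounds $d_H(Q,S)$.

Now take a subset of $B_{2r}(x)$ with pairwise distances $>r$. By (E), we can push it away from $x$ by any factor $\lambda>1$, staying in $S$. This gives a subset of $B_{2\lambda r}(x)$ with pairwise distances $>\lambda r$. For large $\lambda$, choose one $\phi$--preimage of each point. We obtain a $\lambda r/(2L)$--separated subset of a Euclidean ball of radius $3L\lambda r$, whose size is bounded in terms of $n$ and $L$.
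\end{proof}

\section{Splitting near infinity}\label{splitting}
In this section $S\subset X$ is admissible, and $p\in S$ is a base point.

\subsection{The cone at infinity}
Define
\[
T=\{a\in C_TX\mid d(\exp_p(ta),S)=o(t)\text{ as }t\to\infty\}.
\]
This is a closed cone which does not depend on $p$. Its unit sphere is denoted $\partial S$. By (E), each $x\in S$ equals $\exp_p(\hat x)$ for some $\hat x\in T$ of norm $d(p,x)$.

For $x_j\in X$ and $t_j\to\infty$, write $x_j/t_j\to a$ if $d(x_j,\exp_p(t_ja))=o(t_j)$. If also $y_j/t_j\to b$, then $d(x_j,y_j)/t_j\to d(a,b)$. By definition, every point of $T$ is such a limit of points of $S$. The next lemma uses only (E) and (D).

\begin{lem}\label{cone}\
\begin{enumerate}
\item $T$ satisfies \textup{(D)}. In particular $T$ is proper and $\partial S$ is compact.
\item If $x_j\in S$ and $d(p,x_j)=O(t_j)$, then along a subsequence $x_j/t_j\to a$ for some $a\in T$.
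\item For $q,a\in T$ and $\lambda\ge1$, there is $a'\in T$ with $a\in\overline{qa'}$ and $d(q,a')=\lambda d(q,a)$.
\end{enumerate}
\end{lem}

\begin{proof}
A configuration violating (D) in $T$ would give one in $S$. This proves (1). For (2), take a limit point of $\hat x_j/t_j$ and use that $\exp_p$ is $1$--Lipschitz. For (3), write $q$ and $a$ as limits of points of $S$, apply (E) to those points, and use (2).
\end{proof}

We now measure how far a subset $Y$ of a $CAT(0)$ space is from being a cone with tip $q$ at scale $\rho$. Put
\[
\beta_Y(q,\rho)=\frac1\rho\,\sup\,\bigl(d(y',z')-2d(y,z)\bigr).
\]
The supremum is over all $y,z\in Y\cap\bar B(q,\rho)$ and $y',z'\in Y$ such that $y$ and $z$ are the midpoints of $\overline{qy'}$ and $\overline{qz'}$. It is taken to be $0$ if there are no such points. The following proof adapts the packing argument of \cite[Lemma 3.13]{BKS} to small scales in $T$.

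\begin{lem}\label{smallscale}
For every $\xi\in T$, we have $\beta_T(\xi,\rho)\to0$ as $\rho\to0$.
\end{lem}

\begin{proof}
Let $A_\rho$ be the set $T\cap\bar B(\xi,\rho)$ with the metric $d/\rho$. For $\rho\le\rho'$, Lemma \ref{cone}(3) gives a radial map $A_\rho\to A_{\rho'}$, which does not decrease distances.

Fix $\eta>0$. The maximal size of an $\eta$--separated subset of $A_\rho$ is finite and nondecreasing in $\rho$. So it equals a constant $m$ for small $\rho$. For such $\rho$, let $s(\rho)$ be the supremum of the sum of all pairwise distances in an $\eta$--separated $m$--element subset of $A_\rho$. This is also nondecreasing, so $s(2\rho)-s(\rho)\to0$ as $\rho\to0$.

For small $\rho$ we can therefore choose an $\eta$--separated set $\{a_1,\dots,a_m\}\subset A_\rho$ whose sum exceeds $s(2\rho)-\eta$. Let $\{a'_1,\dots,a'_m\}\subset A_{2\rho}$ be its radial image. No pairwise distance decreases, so each one increases by less than $\eta$. By maximality of $m$, every point of $A_{2\rho}$ is within $\eta$ of some $a'_j$.

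Let $y,z,y',z'$ be as in the definition of $\beta_T(\xi,\rho)$. Choose $a_j'$ and $a_l'$ within $\eta$ of $y'$ and $z'$ in $A_{2\rho}$. By convexity, $a_j$ and $a_l$ are within $\eta$ of $y$ and $z$ in $A_\rho$. Hence $d(y',z')/(2\rho)\le d(y,z)/\rho+5\eta$, and so $\beta_T(\xi,\rho)\le10\eta$.
\end{proof}

\subsection{Producing linear functions}
\begin{lem}\label{split}
Let $q_i\in X$ and $x_i\in S$ satisfy $\rho_i=d(q_i,x_i)\to\infty$ and $\beta_S(q_i,2\rho_i)\to0$. Let $r>1$. Then for $\omega$--almost all $i$ there is a unit vector $v_i\in E_r(x_i)$ with $d(x_i+v_i,q_i)<\rho_i$.
\end{lem}

\begin{proof}
Let $y=\lim_\omega y_i$ be a point of $S_\omega$. By (E) there are constant speed rays $c^y_i$ with $c_i^y(0)=q_i$, $c^y_i(1)=y_i$ and $c_i^y([1,\infty))\subset S$. Put
\[
\ell_y(s)=\lim\nolimits_\omega c^y_i(1+s/\rho_i).
\]
This is a unit speed line with $\ell_y(0)=y$ and $\ell_y([0,\infty))\subset S_\omega$.

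For a second point $z\in S_\omega$, consider the convex function $f_i(u)=d(c^y_i(u),c^z_i(u))$. We have $f_i(0)=0$, $f_i(1)=O(1)$, and $f_i(2)=o(\rho_i)$ by the assumption on $\beta_S$. So $f_i(1+s/\rho_i)\le f_i(1)+o(1)$ for each fixed $s\in\R$. Thus $d(\ell_y(s),\ell_z(s))\le d(y,z)$ for all $s$, and all the lines $\ell_y$ are parallel.

It follows that $S_\omega$ lies in a convex product $\R\times X_1\subset X_\omega$, and is invariant under positive translations of $\R$. By Lemma \ref{limit}, the segment from $\ell_y(1)$ to $y$ extends to a ray in $S_\omega$. In the product, this extension must follow $\ell_y$. Hence $S_\omega=\R\times S_1$ for some $S_1\subset X_1$.

The negative of the first coordinate is thus a unit vector $e\in E(S_\omega)$. The point $x_\omega+e=\ell_{x_\omega}(-1)$ is the limit of the points of $\overline{x_iq_i}$ at distance $1$ from $x_i$. Lemma \ref{transfer} now gives $v_i$ with $\lim_\omega(d(x_i+v_i,q_i)-\rho_i)=-1$.
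\end{proof}

\begin{prop}\label{window}
Let $\gamma$ be a ray tending to $\xi\in\partial S$, and let $r>1$. There is $\theta_0>0$ such that for every $\theta\in(0,\theta_0]$ there is $t(\theta)$ with the following property. If $t\ge t(\theta)$ and $x\in S$ satisfy
\[
\theta t\le d(x,\gamma(t))\le\theta_0t,
\]
then $d(x+v,\gamma(t))<d(x,\gamma(t))$ for some unit vector $v\in E_r(x)$.
\end{prop}

\begin{proof}
We first note that for $0<\theta\le\theta'$,
\begin{equation}\label{limsup}
\limsup_{t\to\infty}\ \sup_{\theta\le\rho\le\theta'}\beta_S(\gamma(t),\rho t)\le\sup_{\rho\le\theta'}\beta_T(\xi,\rho).
\end{equation}
Indeed, let $t_j\to\infty$ and $\rho_j\to\rho\in[\theta,\theta']$, and take quadruples as in the definition of $\beta_S(\gamma(t_j),\rho_jt_j)$. We have $\gamma(t_j)/t_j\to\xi$. By Lemma \ref{cone}(2), the quadruples divided by $t_j$ subconverge to a quadruple as in the definition of $\beta_T(\xi,\rho)$.

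Suppose the proposition fails for $\theta_0=1/i$, for every $i$. Then there is $\theta_i\in(0,1/i]$ for which counterexamples $(t,x)$ exist with arbitrarily large $t$. Put $\delta_i=\sup_{\rho\le2/i}\beta_T(\xi,\rho)$, which tends to $0$ by Lemma \ref{smallscale}. By \eqref{limsup}, we can choose a counterexample $(t_i,x_i)$ such that $\rho_i=d(x_i,\gamma(t_i))\ge i$ and $\beta_S(\gamma(t_i),2\rho_i)\le\delta_i+1/i$. This contradicts Lemma \ref{split}.
\end{proof}

\section{The structure of admissible sets}\label{structuresec}
\subsection{Parallel rays}
Let $S\subset X$ be admissible, and let $\gamma$ be a ray tending to $\xi\in\partial S$. For $0<\epsilon<1$ put
\[
U_\epsilon=U_\epsilon(\gamma)=\bigcup_{t\ge1/\epsilon}\bar B(\gamma(t),\epsilon t).
\]
These sets are closed, meet $S$, and shrink as $\epsilon$ decreases. By convexity of the distance function, $U_\epsilon$ is convex and contains the ray from each of its points to $\xi$. If $\gamma'$ is asymptotic to $\gamma$, then each $U_\epsilon(\gamma)$ contains some $U_{\epsilon'}(\gamma')$.

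\begin{definition}\label{good}
Let $R\ge2$. A point $x\in S$ is \emph{$R$--good} if the ray $c$ from $x$ to $\xi$ lies in $S$, and for each $t\ge0$ there is a unit vector $e_t\in E_R(c(t))$ with
\[
c(t+s)=c(t)+se_t\qquad(0\le s<1).
\]
\end{definition}

By restriction, an $R$--good point is $R'$--good for $2\le R'\le R$.

\begin{lem}\label{axis}
Let $R\ge5$, and let $x$ be $R$--good with ray $c$.
\begin{enumerate}
\item The balls $B_{R-2}(c(t))$, for $t\ge0$, are all isometric.
\item If $y\in B_{R-2}(x)$, then the ray $c'$ from $y$ to $\xi$ lies in $S$, and $d(c(t),c'(t))=d(x,y)$ for all $t$.
\item If $y\in S$ and $d(x,y)\le1$, then $y$ is $(R-1)$--good.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) follows by applying Lemma \ref{translate} repeatedly.

If $t<t'<t+1$, then $e_t$ and $e_{t'}$ both move $c(t')$ along $c$ for a short time. By Lemma \ref{linear}(2), they have the same restriction to $B_R(c(t))\cap B_R(c(t'))$. Given $y\in B_{R-2}(x)$, define a path $c'$ in $S$ by $c'(0)=y$ and
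\begin{equation}\label{flow}
c'(t+s)=c'(t)+se_t
\end{equation}
for $t=0,\frac12,1,\dots$ and $0\le s\le\frac12$. By induction, this is well defined and $d(c(t),c'(t))=d(x,y)$ for all $t$. Since the vectors $e_t$ agree on overlaps, \eqref{flow} holds for all $t\ge0$ and $0\le s<1$. So $c'$ is a local geodesic, hence a ray, and it is asymptotic to $c$. This proves (2). For (3), restrict $e_t$ to $B_{R-1}(c'(t))\subset B_R(c(t))$ and use \eqref{flow}.
\end{proof}

The following proposition is the heart of the paper.

\begin{prop}\label{key}
For every $R\ge2$ there is $\epsilon>0$ such that all points of $S\cap U_\epsilon$ are $R$--good.
\end{prop}

\begin{proof}
We prove the following statement by induction on $k\ge-1$.
\begin{enumerate}
\item[$(A_k)$] For every $r\ge3$ there is $\epsilon>0$ such that each $x\in S\cap U_\epsilon$ with $k_r(x)\le k$ is $(r+2)$--good.
\end{enumerate}
The case $k=-1$ is vacuous, and $(A_N)$ gives the proposition. Assume $(A_{k-1})$ and fix $r\ge3$. Applying $(A_{k-1})$ with $r+3$ in place of $r$, we get $U=U_\epsilon$ such that
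\begin{equation}\label{lower}
\text{every }x\in S\cap U\text{ with }k_{r+3}(x)<k\text{ is }(r+3)\text{--good.}
\end{equation}
Let $\mathcal B$ be the set of $x\in S\cap U$ which satisfy $k_r(x)\le k$ and are not $(r+2)$--good. We must show that $\mathcal B$ misses some $U_{\epsilon'}$.

For $x\in\mathcal B$, \eqref{lower} gives $k\le k_{r+3}(x)\le k_r(x)\le k$. So restriction identifies $E_{r+3}(x)$ with $E_r(x)$, and
\[
D_x=\{x+v\mid v\in E_r(x),\ |v|\le1\}
\]
is a flat $k$--dimensional disc.

\textit{Step 1: if $x\in\mathcal B$, then $D_x\cap U\subset\mathcal B$.}
Let $y=x+v\in D_x\cap U$. By Lemma \ref{translate}, $k_r(y)=k$. Suppose that $y$ is $(r+2)$--good, with ray $c\subset U$. By Lemma \ref{axis}(1), $k_r(c(t))=k$ for all $t$. For each $t$ there are two cases. If $k_{r+3}(c(t))=k$, then the restriction $E_{r+3}(c(t))\to E_{r+2}(c(t))$ is onto, so $e_t$ extends to $B_{r+3}(c(t))$. If $k_{r+3}(c(t))<k$, then such an extension exists by \eqref{lower}. Therefore $y$ is $(r+3)$--good. By Lemma \ref{axis}(3), $x$ is $(r+2)$--good, a contradiction. So $y\in\mathcal B$.

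Since $k_r(y)=k$, every element of $E_r(y)$ is the restriction of an element of $E_{r+3}(x)$. Hence
\begin{equation}\label{discs}
D_{x+v}=\{x+w\mid w\in E_{r+3}(x),\ |w-v|\le1\}.
\end{equation}
In particular $x\in D_y$.

\textit{Step 2: each $x_0\in\mathcal B$ lies in a closed convex set $M\subset\mathcal B$ such that, for all $x\in M$,}
\begin{equation}\label{leaf}
M\cap B(x,1)\subset D_x\cap U\subset M.
\end{equation}
A \emph{chain} is a sequence $x_0,x_1,\dots,x_m$ with $x_{j+1}\in D_{x_j}\cap U$. Its length is $\sum d(x_j,x_{j+1})$. Let $M$ be the set of endpoints of chains starting at $x_0$. By Step 1, $M\subset\mathcal B$ and chains can be reversed. Let $d_M$ be the metric on $M$ given by the infimal length of chains. Since each $D_x\cap U$ is convex, $(M,d_M)$ is a connected length space.

By \eqref{discs}, a chain of length less than $1$ starting at $x$ stays in $D_x$. So the closed $d_M$--ball of radius $\frac12$ about $x$ is the compact convex set $\{x+v\mid|v|\le\frac12\}\cap U$, and $d_M=d$ on this ball. Thus $(M,d_M)$ is complete and locally compact, and its inclusion in $X$ is locally isometric. By fact (iii) of Section \ref{cat}, $d_M=d$. Hence $M$ is closed and convex, and \eqref{leaf} holds.

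\textit{Step 3: $\mathcal B$ misses some $U_{\epsilon'}$.}
Take $\theta_0$ and $t(\theta)$ from Proposition \ref{window}. We may assume that $\theta_0\le\epsilon$ and $t(\theta)\ge1/\epsilon$. Put $\epsilon'=\min\{\theta_0/2,\ 1/t(\theta_0/2)\}$, and suppose that $x_0\in\mathcal B\cap U_{\epsilon'}$. Let $M$ be as in Step 2, and let $f(t)=d(\gamma(t),M)$. We claim that
\begin{equation}\label{gap}
f(t)/t\notin[\theta,\theta_0]\qquad\text{for }t\ge t(\theta).
\end{equation}
Otherwise, let $x$ be the point of $M$ nearest to $\gamma(t)$. Proposition \ref{window} gives a point $x+v\in D_x$ which is closer to $\gamma(t)$. It lies in $\bar B(\gamma(t),\epsilon t)\subset U$, and hence in $M$ by \eqref{leaf}. This is impossible.

Since $x_0\in U_{\epsilon'}$, we have $f(t_0)/t_0\le\theta_0/2$ for some $t_0\ge t(\theta_0/2)$. By \eqref{gap} and continuity, $f(t)/t<\theta_0/2$ for all $t\ge t_0$. Applying \eqref{gap} to every $\theta$ now gives $f(t)=o(t)$. As $f$ is convex, it is bounded. So the ray $c$ from $x_0$ to $\xi$ is a limit of segments in $M$, and therefore lies in $M$.

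By \eqref{leaf}, $c([t,t+1))$ is a radius of the disc $D_{c(t)}$ for every $t$. Since $E_r(c(t))=E_{r+3}(c(t))$, the point $x_0$ is $(r+3)$--good. This contradicts $x_0\in\mathcal B$.
\end{proof}

Together with Lemma \ref{axis}(2), this gives the following.

\begin{cor}\label{parallel}
For every $r>0$ there is $\epsilon(r)>0$ with the following property. If $x\in S\cap U_{\epsilon(r)}$ and $y\in B_r(x)$, then the rays $c,c'$ from $x,y$ to $\xi$ lie in $S$, and $d(c(t),c'(t))$ is constant.
\end{cor}

\subsection{Producing blocks}
\begin{proof}[Proof of Theorem \ref{blocks}]
Fix $N$. We prove the following statement by descending induction on $m$.
\begin{enumerate}
\item[$(P_m)$] If $\R^m\times S$ is admissible in $\R^m\times X$ with constant $N$, then $S$ is a finite union of blocks.
\end{enumerate}
It is vacuous for $m>N$, and $(P_0)$ is the theorem. Assume $(P_{m+1})$, and let $S$ be as in $(P_m)$. Viewing $X$ as $\{0\}\times X$, we see that $S$ inherits (E), (D) and the conclusion of Corollary \ref{parallel}.

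Fix $\xi\in\partial S$. In Steps 1--3 we cover some $S\cap U_{\epsilon'}$ by finitely many blocks contained in $S$. By Corollary \ref{parallel}, $S$ contains a ray to $\xi$. By (E), every such ray extends to a line in $S$. So we may take $\gamma$ to be a line in $S$. Let $b$ be the Busemann function of $\xi$ with $b(\gamma(t))=-t$. Let $\mathcal L$ be the set of lines $\ell\colon\R\to S$ with $\ell(+\infty)=\xi$ and $b(\ell(t))=-t$. Every point of $S\cap U_{\epsilon(r)}$ lies on a line in $\mathcal L$.

\textit{Step 1: the cross section at $\xi$.}
Form $(X_\omega,S_\omega)$ using the base points $\gamma(i)$. Each $\ell\in\mathcal L$ gives a line $\ell_\omega(s)=\lim_\omega\ell(i+s)$ in $S_\omega$, which is parallel to $\gamma_\omega$. Write the parallel set of $\gamma_\omega$ as $\R\times X_1$, with $\gamma_\omega(s)=(s,y_*)$. Since $b$ is $1$--Lipschitz, $d(\ell_\omega(s),\gamma_\omega(s'))\ge|s-s'|$ for all $s,s'$. This forces $\ell_\omega(s)=(s,[\ell])$ for some point $[\ell]\in X_1$.

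Let $\ell,\ell'\in\mathcal L$ and $t,t'\in\R$. The function $g(u)=d(\ell(t+u),\ell'(t'+u))$ is nonincreasing, and its limit as $u\to\infty$ is
\[
\delta=\sqrt{(t-t')^2+d([\ell],[\ell'])^2}.
\]
We claim that
\begin{equation}\label{exact}
\text{if }\ell(t)\in U_{\epsilon(r)}\text{ and }\delta<r,\text{ then }d(\ell(t),\ell'(t'))=\delta .
\end{equation}
Indeed, if $g(u)<r$ for some $u\ge0$, then $g$ is constant on $[u,\infty)$ by Corollary \ref{parallel}. So on $[0,\infty)$ the continuous function $g$ takes no value in $(\delta,r)$, and hence equals $\delta$.

Put $S_1=\{[\ell]\mid\ell\in\mathcal L\}$. We show that $S_\omega=\R\times S_1$. Let $y=\lim_\omega y_i$, where $y_i\in S$ and $d(y_i,\gamma(i))\le\rho$. For large $i$ we can write $y_i=\ell_i(i+s_i)$, with $\ell_i\in\mathcal L$, $|s_i|\le\rho$ and $d([\ell_i],y_*)\le\rho$. By \eqref{exact}, there is $t_1$ such that $d(\ell_i(t),\gamma(t))\le\rho$ for all $t\ge t_1$ and all these $i$. Since $S$ is proper, the lines $\ell_i$ converge along $\omega$ to some $\ell\in\mathcal L$. Moreover
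\[
d(\ell_i(i+s_i),\ell(i+s_i))\le d(\ell_i(t_1),\ell(t_1))
\]
for large $i$, and the right side tends to $0$ along $\omega$. So $y$ lies on $\ell_\omega$.

By Lemma \ref{limit}, $\R^{m+1}\times S_1$ is admissible with constant $N$ in $\R^m\times X_\omega$, and hence in $\R^{m+1}\times X_1$. By $(P_{m+1})$, $S_1$ is a finite union of blocks $C_j\times K_j$.

\textit{Step 2: lifting the blocks to $S$.}
For each $y\in S_1$ choose $\ell_y\in\mathcal L$ with $[\ell_y]=y$. Choose $r\ge1$ such that $\{0\}\times K_j\subset B(y_*,r/4)$ for all $j$, and put $\epsilon=\epsilon(r)$.

Let $C\times K$ be one of the blocks, where $C$ is spanned by $v_1,\dots,v_l$. Define $\lambda(\sum a_iv_i)=\sum a_i|v_i|/\epsilon$, so that $\lambda(c)\ge|c|/\epsilon$ on $C$. The set
\[
G=\{(t,c)\in\R\times C\mid t\ge r/\epsilon+\lambda(c)\}
\]
is a flat cone of dimension $l+1$. Define
\[
\Phi\colon G\times K\to S,\qquad\Phi(t,c,z)=\ell_{(c,z)}(t).
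\]

Fix $(t,c)\in G$ and $z\in K$. Since $\gamma(t)\in U_\epsilon$, \eqref{exact} gives $d(\Phi(t,0,z),\gamma(t))\le r/4$. Now move from $0$ to $c$ along the segment in $C$, in steps shorter than $r$, and apply \eqref{exact} at each step. By induction, every point $c'$ reached satisfies
\[
d(\Phi(t,c',z),\gamma(t))\le|c'|+r/4\le\epsilon t .
\]
In particular $\Phi(t,c',z)\in U_\epsilon$, which justifies the next step. So the image of $\Phi$ lies in $U_\epsilon$. By \eqref{exact}, $\Phi$ preserves all distances less than $r$.

For each $z\in K$, the map $\Phi(\cdot,z)$ sends segments of $G$ to local geodesics. It is therefore an isometry onto a closed convex set $G_z$. Let $z,z'\in K$ and $g\in G$, and note that $d(z,z')<r/2$. The distance from $\Phi(g,z)$, restricted to $G_{z'}$, has a local minimum at $\Phi(g,z')$, with value $d(z,z')$. By convexity this is the global minimum. Fact (ii) of Section \ref{cat} now gives
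\[
d(\Phi(g,z),\Phi(g',z'))^2=|g-g'|^2+d(z,z')^2 .
\]
Thus the image of $\Phi$ is a block.

\textit{Step 3: these blocks cover $S\cap U_{\epsilon'}$ for small $\epsilon'\le\epsilon$.}
Let $x\in S\cap U_{\epsilon'}$, say $d(x,\gamma(t'))\le\epsilon't'$ with $t'\ge1/\epsilon'$. Write $x=\ell(t)$ with $\ell\in\mathcal L$. Then $t\ge(1-\epsilon')t'$ and $d([\ell],y_*)\le\epsilon't'$. So $[\ell]=(c,z)$ lies in one of the blocks $C\times K$, with $|c|\le\epsilon't'+r/4$. There are finitely many blocks, and on each of them $\lambda(c)$ is at most a constant times $|c|$. Hence $(t,c)\in G$ once $\epsilon'$ is small enough, independently of $x$. Applying \eqref{exact} with $\delta=0$ gives $x=\Phi(t,c,z)$.

\textit{Step 4: covering all of $S$.}
Fix $p\in S$, and let $\gamma_\xi$ be the ray from $p$ to $\xi\in\partial S$. By Steps 1--3, some set $S\cap U_{\epsilon_\xi}(\gamma_\xi)$ is covered by finitely many blocks in $S$. By Lemma \ref{cone}(1), finitely many of the balls $B(\xi,\epsilon_\xi)\subset C_TX$ cover $\partial S$. Let $t_*$ be the largest of the corresponding numbers $1/\epsilon_\xi$.

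If $x\in S$ and $t=d(p,x)\ge t_*$, then $\hat x/t$ lies in one of these balls. So $d(x,\gamma_\xi(t))\le\epsilon_\xi t$, and $x\in U_{\epsilon_\xi}(\gamma_\xi)$. The remaining points lie in the compact set $S\cap\bar B(p,t_*)$, which is itself a block.
\end{proof}

Call $S$ \emph{locally polyhedral} if each of its bounded subsets is covered by finitely many subsets of $S$ isometric to compact convex Euclidean polytopes.

\begin{cor}\label{polyhedral}
A locally polyhedral admissible set is a finite union of blocks whose compact factors are convex polytopes.
\end{cor}

\begin{proof}
Add to $(P_m)$ the hypothesis that $\R^m\times S$ is locally polyhedral, and the conclusion that the compact factors are polytopes. Polytopes can be subdivided into small ones, so the hypothesis passes to ultralimits by the last assertion of Lemma \ref{limit}. It also passes from $\R^m\times S$ to $S$, because the projection to $\R^m$ is affine on each polytope. Step 2 does not change the compact factors. In Step 4, cover $S\cap\bar B(p,t_*)$ by polytopes.
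\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{structure}]
Let $S$ be the support set given by Lemma \ref{quasiflat}. It is admissible by Lemmas \ref{extension}, \ref{patterna} and \ref{patternb}. So Theorem \ref{blocks} applies. In case (b), $S$ is a subcomplex, and only finitely many of its cells meet any bounded set. So Corollary \ref{polyhedral} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $S$ as a finite union of blocks $C_j\times K_j$. We have $\dim C_j\le\dim X=n$. Let $S'$ be the union of the blocks with $\dim C_j=n$.

Since $S$ is quasi-isometric to $\E^n$, there is $a>0$ such that, for large $\rho$, every ball $B_\rho(x)$ contains a $1$--separated set of at least $a\rho^n$ points. In a block with $\dim C_j<n$, a $1$--separated set of diameter at most $2\rho$ has $O(\rho^{n-1})$ points. So for large $\rho$, every ball $B_\rho(x)$ meets $S'$. Thus $d_H(Q,S')<\infty$. Finally, each block of $S'$ is at finite Hausdorff distance from a flat cone $C_j\times\{z_j\}$ with $z_j\in K_j$.
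\end{proof}

\begin{proof}[Proof of Corollary \ref{boundary}]
By Theorem \ref{main}, $\Lambda$ is the union of the boundaries of the cones $C_j$, and each of these is a spherical $(n-1)$--simplex. The ray from $p$ to a boundary point of $C_j$ stays within $d(p,o_j)$ of the asymptotic ray from the tip $o_j$ of $C_j$.
\end{proof}

\begin{remark}
The same proof applies to any nonempty support set $S$ of a class in $\Hp_n(X)$ which satisfies $a^{-1}r^n\le\mathcal H^n(B_r(x))\le ar^n$ for all $x\in S$ and $r>0$, where $\mathcal H^n$ is Hausdorff measure and $a$ is a constant. Indeed, these bounds imply (D) and the lower bound on separated sets used above. By the monotonicity and lower density estimates in \cite[Appendix]{Hua}, they hold for all the classes of $Cr^n$ growth studied there.
\end{remark}

\section{Examples}\label{examples}
\begin{example}[Cocompactness is needed]\label{ex1}
Let $Y$ be the plane with the metric $dr^2+f(r)^2d\theta^2$, where $f(r)=2r-\arctan r$. Its curvature $-f''/f$ is negative everywhere, so $Y$ is a proper $CAT(0)$ space with no $2$--dimensional flat cone. Since $r\le f(r)\le2r$, the whole of $Y$ is a $2$--quasiflat. A polyhedral example of the same kind appears in \cite{BKS}.
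\end{example}

\begin{example}[Properness is needed]
Choose a maximal $1$--separated set $\mathcal N$ in the plane $Y$ of Example \ref{ex1}. Glue copies of $Y$ along the points of $\mathcal N$ in the pattern of a tree, so that at each gluing point there is exactly one copy of the pointed space $(Y,y)$ for every $y\in\mathcal N$. The result is a complete $2$--dimensional $CAT(0)$ space. Its isometry group is transitive on the gluing points, so it acts coboundedly. Each copy of $Y$ is a quasiflat. A $2$--dimensional flat cone has no cut points, so it would lie in a single copy of $Y$, which is impossible.
\end{example}

\begin{example}[Orthants do not suffice]
Take a fine geodesic triangulation of the round $2$--sphere of radius $10$, with angles bounded away from $0$. Replace each triangle by the triangle with the same side lengths on the unit sphere, and call the resulting surface $\Sigma$. All angles increase strictly. So every vertex has cone angle greater than $2\pi$, and $\Sigma$ is locally $CAT(1)$. As the triangulation gets finer, $\Sigma$ becomes bi-Lipschitz to the sphere of radius $10$ with constant tending to $1$.

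If $\Sigma$ were not $CAT(1)$, it would contain an isometrically embedded circle of length less than $2\pi$ \cite[II.4.16]{BH}. By the isoperimetric inequality on the large sphere, this circle would bound a disc of area less than $2\pi$. The Gauss--Bonnet formula shows that such a disc has area at least $2\pi$. So $\Sigma$ is $CAT(1)$.

The Euclidean cone $X$ over $\Sigma$ is therefore $CAT(0)$, and it is bi-Lipschitz to $\E^3$. Tile the cone over each triangle by translates of the parallelepiped spanned by its three unit edge vectors. This makes $X$ a complex as in Theorem \ref{main}(b). A $3$--dimensional orthant in $X$ would give an isometrically embedded spherical triangle with three right angles in the Tits boundary $\Sigma$. Its interior would be an open subset of $\Sigma$ containing no vertex. This is impossible when the triangulation is fine.
\end{example}

\end{document}
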